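\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sum}{\sum\nolimits_{x,k}}
\allowdisplaybreaks

\begin{document}
\title{Stability of Riemann solutions and convergence for the fully discrete Jin--Xin and Lax--Friedrichs schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that weak Riemann solutions of a strictly hyperbolic $n\times n$ system are time-asymptotically stable under small $\ell^2$ perturbations for a class of fully discrete conservative schemes. The class contains the relaxed Jin--Xin scheme and the Lax--Friedrichs scheme. The Riemann solution may be any superposition of shock waves, rarefaction waves and contact discontinuities with straight wave curves. We need no relation among the wave strengths, no entropy, and no arithmetic condition on the shock speeds. It follows that the schemes converge at a fixed CFL number for all such Riemann problems, including those of the full Euler equations of a polytropic gas. The $L^1$ error is $O(\sqrt{t\Delta x})$, and this rate is attained when a contact discontinuity is present.
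\end{abstract}

\section{Introduction}

Consider a system of conservation laws
\begin{equation}\label{cl}
u_t+f(u)_x=0,\qquad u\in\R^n,\ x\in\R,\ t>0,
\end{equation}
together with its relaxation approximation
\begin{equation}\label{jx}
u_t+v_x=0,\qquad v_t+a^2u_x=\frac1\varepsilon\,[f(u)-v].
\end{equation}
Jin and Xin \cite{JX} proposed \eqref{jx} as a source of difference schemes for \eqref{cl}. Upwind differencing followed by the limit $\varepsilon\to0$ gives their first order relaxed scheme
\begin{equation}\label{jxs}
u_j^{k+1}=u_j^k-\frac{\Delta t}{2\Delta x}\big[f(u_{j+1}^k)-f(u_{j-1}^k)\big]
+\frac{a\Delta t}{2\Delta x}\big[u_{j+1}^k-2u_j^k+u_{j-1}^k\big].
\end{equation}
For $a\Delta t=\Delta x$ this is the Lax--Friedrichs scheme. Our aim is to determine the large time behavior of \eqref{jxs}, and of a general class of schemes like it, for data with different limits $u_\pm$ at $\pm\infty$. For Riemann data, letting $k\to\infty$ is the same as refining the mesh. The problem therefore contains the question of whether the scheme computes the solution of the Riemann problem.

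Much is known when time is continuous. For \eqref{jx}, a single shock wave and a single contact wave were treated in \cite{HL} and \cite{HPW}. Zheng \cite{Zheng}, building on the viscous result of Zeng \cite{Zeng}, proved the stability of $n-1$ shocks and one straight contact wave of comparable strengths. Kang, Vasseur and Wang \cite{KVW1,KVW2} combined shocks with rarefaction and contact waves for the Navier--Stokes equations, and Meng \cite{Meng} treated two extremal waves of a general viscous system with a convex entropy. Convergence for all data of small total variation is known for vanishing viscosity \cite{BB}, for the semidiscrete upwind scheme \cite{Bi1}, and for \eqref{jx} itself \cite{Bi2}.

The fully discrete problem is of a different nature, because a shock resonates with the grid. Discrete shock profiles were constructed by Jennings \cite{Je} for scalar equations and by Majda and Ralston \cite{MR} for weak shocks of systems, when the speed measured in cells per step is rational. For such speeds, the nonlinear stability of weak shocks for the Lax--Friedrichs scheme is due to J.-G. Liu and Xin \cite{LX93}, who also treated superpositions of shocks, and to Ying \cite{Yi}. Standing shocks are studied in \cite{Mi,Co1,Co2}. Irrational speeds lead to small divisors \cite{Se}, and T.-P. Liu and Yu \cite{LY} obtained existence and stability under a Diophantine condition. Baiti, Bressan and Jenssen \cite{BBJ} showed that a shock whose speed drifts near a rational number can create an arbitrarily large total variation, so the method of \cite{BB} cannot be carried over. Convergence theorems are available for systems with special structure, such as isentropic gas dynamics \cite{DCL} and straight line systems \cite{BJ}. For general systems we know of no earlier stability theorem for a discrete shock of unrestricted speed, and of none for a discrete shock accompanied by a rarefaction wave. In this paper we prove stability for all weak wave patterns and all speeds, under the same structural condition on the contact fields as in \cite{Zheng}.

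Let us describe the difficulties. If $2\pi m\sigma$ lies within a small distance $\omega$ of $2\pi\Z$ for some integer $m\neq0$, a discrete shock of speed $\sigma$ carries an oscillating tail. Its amplitude is proportional to $\omega$ and its length to $\omega^{-2}$ (cf. \cite{LY,BBJ}). Such tails are uniformly bounded in $L^2$, but not in $L^1$. On the other hand, rarefaction waves and $\ell^2$ perturbations force us to give each shock a time dependent shift. Shifting the tail rigidly produces an error governed by its $L^1$ size, which has no uniform bound. The main new step is to construct a tail that remembers the history of the shift. Each resonant mode is transported at its own characteristic speed, and the error is controlled by the $\ell^2$ norm of the increments of the shift, uniformly in $\sigma$.

The remaining perturbation is estimated one characteristic family at a time. We use the shift and the Poincar\'e inequality of Kang and Vasseur \cite{KV}. Interaction potentials in the spirit of Glimm \cite{Gl} and Bony \cite{Bo} take the place of an entropy. Finally, transversal waves displace a contact wave, which produces a term that the dissipation does not control. We cancel it by letting the perturbation transport the contact wave.

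Section 2 contains the hypotheses and the theorems. Section 3 collects three lemmas on an approximate shock profile. The moving tail is constructed in Section 4, and the theorems are proved in Section 5.

\section{Mathematical setting and main results}

The ratio $\Delta t/\Delta x$ is fixed. After multiplying $f$ and $a$ by it, we may assume $\Delta t=\Delta x$. We work near a state $u_*$, where $f$ is smooth and $f'(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_n(u)$. The left and right eigenvectors satisfy $l_ir_j=\delta_{ij}$, and we write $\partial_i=r_i\cdot\nabla$. Each field is assumed to be either genuinely nonlinear, with the normalization $\partial_i\lambda_i=1$, or linearly degenerate, with $|r_i|=1$.

For functions on $\Z$ or $\R$, let $\tau_sv(x)=v(x+s)$ and $D=1-\tau_{-1}$. The symbol of $D$ is $d(\kappa)=1-e^{-\ii\kappa}$. We study the scheme
\begin{equation}\label{scheme}
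u(\cdot,k+1)=H[u(\cdot,k)],\qquad H[v]=v-DF[v],\qquad F[v]=F(\tau_{-s_*}v,\dots,\tau_{s_*}v),
\end{equation}
where $F$ is smooth and $F(u,\dots,u)=f(u)$. Let $F_s(u)$, $|s|\le s_*$, be the partial derivatives of $F$ at $(u,\dots,u)$. The first two hypotheses are standard for first order schemes (cf. \cite{Co1}).

\begin{itemize}
\item[(H1)] $F_s(u)r_i(u)=q_{is}(u)r_i(u)$ for some scalars $q_{is}(u)$.
\end{itemize}
The scheme linearized at $u$ then acts on the $i$-th field as the operator
\[
A_i(u)=1-D\sum_sq_{is}(u)\tau_s=\sum_sA_{is}(u)\tau_s,
\]
whose symbol is $A_i(u,\kappa)=\sum_sA_{is}(u)e^{\ii s\kappa}$.
\begin{itemize}
\item[(H2)] There is $c>0$ such that $|A_i(u_*,\kappa)|\le1-c\kappa^2$ for $|\kappa|\le\pi$ and all $i$.
\end{itemize}
This inequality persists near $u_*$ with a smaller $c$. Moreover
\begin{equation}\label{nu}
A_i(u,\kappa)=\exp\big(-\ii\lambda_i\kappa-\nu_i\kappa^2+O(\kappa^3)\big),\qquad
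\nu_i(u)=\tfrac12(\lambda_i-\lambda_i^2)-\sum_ss\,q_{is}>0.
\end{equation}
The last hypothesis concerns only the linearly degenerate fields.
\begin{itemize}
\item[(H3)] If the $p$-th field is linearly degenerate, then $\partial_pr_p\equiv0$, so that its wave curves are straight lines. The function $F$ is affine when its arguments range over one such line. The coefficients $A_{ps}(u)$ are nonnegative, and $A_{p,s_p}(u_*)$ and $A_{p,s_p-1}(u_*)$ are positive for some $s_p$.
\end{itemize}

The identity $\partial_pr_p=0$ is the structural condition of \cite{LX97,Zheng}. For \eqref{jxs} the coefficients $A_{is}$ are $(a+\lambda_i)/2$, $1-a$ and $(a-\lambda_i)/2$, and $f$ is affine on a straight contact curve. Thus (H1)--(H3) follow from the structural condition and the subcharacteristic and CFL conditions $|\lambda_i(u_*)|<a<1$.

The Lax--Friedrichs scheme, $a=1$, splits into two independent schemes for $u(2x-k,k)$ and $u(2x-k+1,k)$. Each has the form \eqref{scheme} with $F[v]=\frac12(v+f(v))$. Each satisfies (H1)--(H3) under the structural condition and $|\lambda_i(u_*)|<1$. The structural condition holds for the Euler equations of a polytropic gas, in both Eulerian and Lagrangian coordinates.

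Let $u^R_0(x)=u_-$ for $x<0$ and $u_0^R(x)=u_+$ for $x\ge0$. For $u_\pm$ near $u_*$, the Riemann solution $u^R(x/t)$ of Lax \cite{Lax} consists of states $u_1=u_-,u_2,\dots,u_{n+1}=u_+$ joined by elementary waves. Let $I_S$, $I_R$ and $I_C$ be the sets of families that carry a nontrivial shock, rarefaction wave and contact discontinuity, and let $I$ be their union. We define speeds $\sigma_p$ and strengths $\delta_p>0$ as follows.
\begin{itemize}
\item For $p\in I_S$, $\sigma_p$ is the shock speed and $\delta_p=\lambda_p(u_p)-\sigma_p$.
\item For $p\in I_R$, the fan occupies $|x/t-\sigma_p|\le\delta_p$.
\item For $p\in I_C$, $\sigma_p=\lambda_p(u_p)$ and $u_{p+1}-u_p=2\delta_pr_p$, after a change of the signs of $r_p,l_p$ if necessary.
\end{itemize}

A \emph{discrete shock profile} for the $p$-shock is a continuous function $U_p$ on $\R$ with
\begin{equation}\label{dsp}
U_p(x-\sigma_p)=H[U_p](x),\qquad U_p(-\infty)=u_p,\quad U_p(+\infty)=u_{p+1}.
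\end{equation}
We use the profile supplied by Proposition \ref{tail}, which depends only on the shock and the scheme. Given shifts $X_p(k)$, set
\[
\hat u^p(x,k)=\begin{cases}
U_p\big(x-\sigma_pk-X_p(k)\big),&p\in I_S,\\[2pt]
\text{the centered rarefaction wave from $u_p$ to $u_{p+1}$, at $x/k$},&p\in I_R,\\[2pt]
\dfrac{u_p+u_{p+1}}2+\dfrac{u_{p+1}-u_p}2\,\operatorname{erf}\Big(\dfrac{x-\sigma_pk}{\sqrt{4\nu_p(u_p)k}}\Big),&p\in I_C,
\end{cases}
\]
and $u^a=u_-+\sum_{p\in I}(\hat u^p-u_p)$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}. There are positive constants $\delta_*$ and $C$, depending only on $F$ and $u_*$, with the following property. If
\begin{equation}\label{data}
|u_--u_*|+|u_+-u_*|+\|u(\cdot,0)-u_0^R\|_{\ell^2(\Z)}\le\delta_0\le\delta_*,
\end{equation}
then the solution of \eqref{scheme} exists for all $k\ge0$ and satisfies $|u(x,k)-u_*|\le C\delta_0^{1/8}$. Moreover, there are shifts $X_p(k)$, $p\in I_S$, with
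\[
X_p(0)=0,\qquad \delta_p\sum_{k\ge0}|X_p(k+1)-X_p(k)|^2\le C\delta_0^{1/4},
\]
such that
\begin{equation}\label{limit}
\sup_{x\in\Z}|u(x,k)-u^a(x,k)|\to0\qquad\text{as }k\to\infty.
\end{equation}
\end{theorem}

For a mesh size $\Delta=\Delta x=\Delta t$, put $u^\Delta(x,t)=u(\lfloor x/\Delta\rfloor,\lfloor t/\Delta\rfloor)$.

\begin{theorem}\label{conv}
In Theorem \ref{main}, let $u(\cdot,0)=u_0^R$. Then
\begin{equation}\label{rate}
\|u^\Delta(\cdot,t)-u^R(\cdot/t)\|_{L^1(\R)}\le C\sqrt{t\Delta}\qquad\text{for all }t\ge\Delta.
\end{equation}
As $\Delta\to0$, the convergence is uniform on compact subsets of $\{t>0\}$ that avoid the discontinuities of $u^R$. If $I_C\ne\emptyset$, the left side of \eqref{rate} is also bounded below by a positive multiple of $\sqrt{t\Delta}$ for large $t/\Delta$.
\end{theorem}

Some remarks are in order. The constants do not depend on the ratios of the strengths or on the arithmetic nature of the speeds. Any of the waves may be absent, and the perturbation need not have finite mass. The bound on the numerical solution is part of the conclusion. For the Lax--Friedrichs scheme, Theorem \ref{main} applies on each of the two subgrids, and Theorem \ref{conv} then holds as stated. Strong waves, curved contact curves and general $BV$ data are not covered.

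\medskip
\textbf{Notations.} The constants $C$ and $c$ depend only on $F$ and $u_*$. We write $\jb x=(1+x^2)^{1/2}$. The norm of $\ell^2$ or $L^2$ in the space variable is $\|\cdot\|$, and $L^2_j$ is the space with norm $\|\jb x^jv\|$. We put $g^+(x,k)=g(x,k+1)$ and $\dot X(k)=X(k+1)-X(k)$. Fourier multipliers are identified with their symbols. We extend $F$ from a neighborhood of $(u_*,\dots,u_*)$ to a compactly supported smooth function.

\section{Preliminaries}

In this section and the next, we fix a weak $p$-shock $(u_l,u_r,\sigma)$ near $u_*$, with strength $\delta=\lambda_p(u_l)-\sigma$. Recall from \cite{Lax} that
\[
u_r=u_l-2\delta r_p(u_l)+O(\delta^2),\qquad \lambda_p(u_r)-\sigma=-\delta+O(\delta^2).
\]
Let $\nu=\nu_p(u_l)$ and $c_1=1/(2\max_i\nu_i(u_*))$, and define
\begin{equation}\label{rho}
\rho(x)=\delta\tanh\frac{\delta x}{2\nu},\qquad \mu=D\rho,\qquad \bar\mu(x)=\delta^2e^{-c_1\delta|x|}.
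\end{equation}
Then $2\nu\rho'=\delta^2-\rho^2$ and $\mu=(1+O(\delta))\rho'\le C\bar\mu$. By (H2),
\[
\mathcal D_i(v):=\|v\|^2-\|A_i(u_*)v\|^2\ge c\|Dv\|^2 .
\]
The second inequality in the next lemma is a lattice version of the one used in \cite{KV}.

\begin{lemma}\label{poincare}
Let $v$ be real and square summable on a translate of $\Z$. Then
\begin{gather}
\sum\bar\mu v^2+\delta^2\sum\jb x^{-4}v^2\le C\Big(\|Dv\|^2+\sum\mu v^2\Big),\label{P1}\\
\mathcal D_p(v)-\sum\mu v^2+\frac2\delta\Big(\sum\mu v\Big)^2\ge c\Big(\|Dv\|^2+\sum\mu v^2\Big).\label{P2}
\end{gather}
\end{lemma}

\begin{proof}
Note that $\sum\mu=2\delta$. Averaging the inequality $v(x)^2\le2v(y)^2+2|x-y|\,\|Dv\|^2$ with respect to $\mu(y)$ gives
\[
v(x)^2\le\delta^{-1}\sum\mu v^2+C(|x|+\delta^{-1})\|Dv\|^2,
\]
and \eqref{P1} follows.

Consider the seminorm $V(v)=\min_t(\sum\mu(v-t)^2)^{1/2}$. We have
\begin{equation}\label{var}
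\sum\mu v^2=V(v)^2+\frac1{2\delta}\Big(\sum\mu v\Big)^2 .
\end{equation}
Expansion in Legendre polynomials shows that $\min_t\int_{-1}^1(g-t)^2dz\le\frac12\int_{-1}^1(1-z^2)g_z^2dz$. With $z=\rho/\delta$ this reads $\min_t\int\rho'(g-t)^2dx\le\nu\int g_x^2dx$. Apply it to the piecewise linear interpolant of $v$. On $[x-1,x]$ the interpolant differs from $v(x)$ by at most $|Dv(x)|$. Hence $V(v)\le(\sqrt\nu+C\delta)\|Dv\|$. Trivially, also $V(v)\le C\delta\|v\|$.

Choose $\kappa_0>0$ so that $1-|A_p(u_*,\kappa)|^2\ge\frac32\nu|d(\kappa)|^2$ for $|\kappa|\le\kappa_0$. Use the first bound for the part of $v$ with frequencies $|\kappa|\le\kappa_0$, and the second for the rest. This gives
\[
V(v)\le\big(\sqrt{2/3}+C\delta\big)\mathcal D_p(v)^{1/2}.
\]
So $V(v)^2\le\frac34\mathcal D_p(v)$, and \eqref{P2} follows from \eqref{var}.
\end{proof}

Next we construct an approximate profile. The integer $M$ will be fixed in Section 4. Until then, the constants $C$ and the smallness of $\delta$ may depend on it.

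\begin{lemma}\label{approx}
Let $M\ge3$. There are smooth functions $\Phi$ and $G$ on $\R$ with $\Phi(-\infty)=u_l$, $\Phi(+\infty)=u_r$ and
\begin{gather}
\tau_{-\sigma}\Phi-H[\Phi]=DG,\label{Geq}\\
|\Phi'+\rho'r_p(u_l)|+|\Phi^{(j+2)}|\le C_j\delta\bar\mu,\qquad |G^{(j)}|\le C_j\delta^{M-2}\bar\mu\qquad(j\ge0).\label{Phiest}
\end{gather}
\end{lemma}

\begin{proof}
For any smooth $\Psi$, equation \eqref{Geq} holds with
\[
\Phi(x)=\int_{x-1}^x\Psi,\qquad G(x)=F[\Phi](x)-\int_{x-\sigma}^x\Psi-f(u_l)+\sigma u_l .
\]
Let $\mathcal E$ be the space of smooth functions of $z$ that vanish at $-\infty$ and whose derivatives of all positive orders are $O(e^{-c_1|z|})$. Take $\Psi=u_l+\sum_{j=1}^M\delta^jV_j(\delta x)$ with $V_j\in\mathcal E$, and recall that $\sigma=\lambda_p(u_l)-\delta$. Taylor's formula gives
\[
G(z/\delta)=\sum_{j=1}^M\delta^jG_j(z)+O(\delta^{M+1})\quad\text{in }\mathcal E,
\]
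where $G_j-(f'(u_l)-\lambda_p(u_l))V_j$ depends only on $V_1,\dots,V_{j-1}$. Let $v_j=l_p(u_l)V_j$.

The equation $G_1=0$ says that $V_1=v_1r_p(u_l)$. By (H1), \eqref{nu} and $l_pf''(r_p,r_p)=1$, the equation $l_pG_2=0$ is $\nu v_1'=v_1+v_1^2/2$. We take $v_1=-1-\tanh(z/2\nu)$.

For $j\ge2$, the equations $l_iG_j=0$ with $i\ne p$ determine $l_iV_j\in\mathcal E$. The equation $l_pG_{j+1}=0$ then takes the form $\nu v_j'+\tanh(z/2\nu)v_j=g_j$, with a known $g_j\in\mathcal E$. Its solution
\[
v_j(z)=\nu^{-1}\cosh^{-2}(z/2\nu)\int_0^z\cosh^2(z'/2\nu)g_j(z')\,dz'
\]
belongs to $\mathcal E$, because $c_1<1/\nu$. Thus all the $G_j$ can be made to vanish.

The state $\tilde u=\Psi(+\infty)$ equals $u_r+O(\delta^2)$ and satisfies the Rankine--Hugoniot condition up to $O(\delta^{M+1})$. Since $(f'(u_r)-\sigma)^{-1}=O(\delta^{-1})$, we get $\tilde u-u_r=O(\delta^M)$. Add $\frac12(\tilde u-u_r)v_1(\delta x)$ to $\Psi$. Now $\Phi(+\infty)=u_r$, and $G(z/\delta)$ is $O(\delta^M)$ in $\mathcal E$ and vanishes at both ends. This gives \eqref{Phiest}.
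\end{proof}

In the frame moving with speed $\sigma$, the linearized scheme and its integrated form are
\begin{equation}\label{B}
\widetilde Bw=\tau_\sigma\big(w-D(F'[\Phi]w)\big),\qquad BW=\tau_\sigma\big(W-F'[\Phi]DW\big).
\end{equation}
They satisfy $\widetilde BD=DB$. Put $L=1-B$. The next lemma is a discrete form of Goodman's weighted estimate \cite{Go}.

\begin{lemma}\label{goodman}
For every $\epsilon>0$, the operator $\epsilon+L$ is invertible on $L^2(\R)$. The norm of $(\epsilon+L)^{-1}:L^2_2\to L^2_{-2}$ is at most $C\delta^{-2}$.
\end{lemma}

\begin{proof}
It suffices to consider real $W$. For a large constant $C_0$, set
\[
\alpha_i=1-C_0\operatorname{sgn}(i-p)\rho,\qquad \alpha=\sum_i\alpha_i\,l_i(\Phi)^Tl_i(\Phi),\qquad \|W\|_\alpha^2=\int W^T\alpha W .
\]
Let $\mathcal G=\int(|DW|^2+\mu|W|^2)$. Integrating \eqref{P1} over the translates of $\Z$, we see that the integrals of $\delta\bar\mu|W|^2$, $\bar\mu|W||DW|$ and $\delta|DW|^2$ are $O(\delta)\mathcal G$. The same holds if the factors are translated by bounded amounts. We write $\approx$ for equality up to such terms, with constants depending on $C_0$. With $E=F'[\Phi]DW$, we have
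\[
\|BW\|_\alpha^2-\|W\|_\alpha^2\approx-\sigma\int W^T\alpha'W-2\int W^T\alpha E+\int E^T\alpha E .
\]

Let $D_0=(\tau_1-\tau_{-1})/2$. Each $\tau_sD-D_0$ is divisible by $D^2$. Hence $E=f'(\Phi)D_0W+D(\beta DW)$ up to terms of size $\bar\mu|DW|$, where $\beta$ is a difference operator whose coefficients are smooth functions of $\Phi$. The matrix $\alpha f'(\Phi)$ is symmetric and $D_0$ is skew, so
\[
-2\int W^T\alpha f'(\Phi)D_0W\approx\int W^T(\alpha f'(\Phi))'W .
\]
After a summation by parts, $-2\int W^T\alpha D(\beta DW)+\int E^T\alpha E$ becomes, up to the errors above, a quadratic form in $DW$. We may freeze its coefficients at $\Phi=u_l$, $\alpha_i=1$. The frozen form equals
\[
\sum_i\big(\|A_i(u_l)l_i(u_l)W\|^2-\|l_i(u_l)W\|^2\big)\le-c\|DW\|^2 .
\]

Finally, let $W_i=l_i(\Phi)W$. From \eqref{Phiest} and $\lambda_p(\Phi)-\sigma=O(\delta)$,
\[
W^T\big(\alpha(f'(\Phi)-\sigma)\big)'W\le-\mu W_p^2-cC_0\mu\sum_{i\ne p}W_i^2+C\mu|W|\sum_{i\ne p}|W_i|+O(\delta)\bar\mu|W|^2,
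\]
where $c$ and $C$ do not depend on $C_0$. Taking $C_0$ large and then $\delta$ small, we obtain $\|BW\|_\alpha^2\le\|W\|_\alpha^2-c\mathcal G$.

Thus $B$ is a contraction in $\|\cdot\|_\alpha$, and $\epsilon+L$ is invertible. If $(\epsilon+L)W=h$, then
\[
c\mathcal G\le\|W\|_\alpha^2-\|BW\|_\alpha^2\le2(h,W)_\alpha\le C\|h\|_{L^2_2}\|W\|_{L^2_{-2}} .
\]
Since $\delta^2\|W\|_{L^2_{-2}}^2\le C\mathcal G$ by \eqref{P1}, the lemma follows.
\end{proof}

\section{Discrete shock waves with a moving center}

We stay in the frame of speed $\sigma$, with $x\in\R$ and $k\in\Z$. Call a shift $X:\Z\to\R$ \emph{admissible} if $|\dot X|\le1$ and $\|\dot X\|_{\ell^2}\le\delta^{-1}$. For a function $h$ on $\R$, write $h_X(x,k)=h(x-X(k))$. For a function $g(x,k)$, define its \emph{envelopes}
\[
g^{[q]}(y)=\Big\|\sup_{0\le t\le1}|g(X(k)+y+t,k)|\Big\|_{\ell^q_k},\qquad y\in\Z,\quad q=2,\infty .
\]
For sequences $h(y)$, put
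\[
|h|_0=\sup_y|h|,\qquad |h|_\alpha=\sup_y\jb y^\alpha|h|+\sum_y\jb y^{\alpha-1}|h|\qquad(\alpha=\tfrac12,1,3).
\]
Note that $\|h\|_{\ell^2}\le|h|_{1/2}$ and $|h\tilde h|_1\le|h|_{1/2}|\tilde h|_{1/2}$. This section proves the following result.

\begin{proposition}\label{tail}
There is an integer $M\ge12$ such that, for all small $\delta$ and every admissible $X$, there is a real function $w(x,k)$, continuous in $x$, with these properties.
\begin{enumerate}
\item[\rm(1)] $w(\cdot,k)$ depends only on the values $X(k')$ with $k'\le k$, and $|w^{[\infty]}|_{1/2}\le\delta^{10}$.
\item[\rm(2)] With $J=F[\Phi_X+w]-F[\Phi_X]$,
\begin{equation}\label{taileq}
w^+-\tau_\sigma\big(w-D(G_X+J)\big)=R_1+DR_2,\qquad
\|R_1^{[2]}\|_{\ell^1}+\|R_2^{[2]}\|_{\ell^2}\le\delta^{10}\|\dot X\|_{\ell^2}.
\end{equation}
\item[\rm(3)] For $X=0$, the function $w=\bar w(x)$ is independent of $k$, and $U=\Phi+\bar w$ is a discrete shock profile. For general $X$, $w(X(k)+\cdot,k)\to\bar w$ uniformly as $k\to\infty$.
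\end{enumerate}
\end{proposition}

In this section, $\lesssim$ denotes an inequality up to a factor $C\delta^{-n_0}$, where the exponent $n_0$ is an absolute constant. In particular $n_0$ does not depend on $M$, so these losses can be compensated at the end by taking $M$ large.

\subsection{Function spaces}

Let $\TT g=g^+$ and $Z=\TT-1$. Fix a number $\vartheta>0$ with $\|\dot X\|_{\ell^2}\le\vartheta\le\delta^{-1}$. It will enter the estimates but not the construction.

Choose $\psi\in C_c^\infty(-4,4)$ with $\sum_m\psi(\kappa-2\pi m)=1$. Then $\psi=1$ on $[-2,2]$. Let $P_m$ be the multiplier $\psi(\kappa-2\pi m)$. For bounded $g$, continuous in $x$, define
\[
\|g\|_\alpha=\sum_{m\in\Z}\jb m^2\Big(|(P_mg)^{[\infty]}|_\alpha+\vartheta^{-1}|(ZP_mg)^{[2]}|_\alpha\Big),\qquad\alpha=0,\tfrac12,1,3 .
\]
These norms are complete. Summing over unit frequency blocks in this way is a familiar device; see for instance \cite{Sj}.

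A multiplier is \emph{tame} if its derivatives of orders $0,\dots,5$ are $\lesssim1$. On each block its kernel is $\lesssim\jb x^{-5}$. So, on a block, its effect on envelopes is dominated by convolution with $\jb y^{-5}$. This convolution is bounded for all the norms $|\cdot|_\alpha$ and on $\ell^1$ and $\ell^2$. Hence tame multipliers have norm $\lesssim1$ for $\|\cdot\|_\alpha$. The operators $P_m$ and $\TT$, and translations by bounded amounts, have norm at most $C$.

We have $|Zh_X|\le|\dot X|\sup|h'|$, with the supremum taken over nearby points. Together with Lemma \ref{approx}, this gives
\begin{equation}\label{fixed}
\|\Phi_X\|_0\le C,\qquad\|G_X\|_1\le C\delta^{M-1}.
\end{equation}
Likewise $\|h_X\|_3\lesssim1$ if $|h^{(j)}|\le C_je^{-c_1\delta|x|}$ for all $j\ge0$. We call a finite sum of bounded translations with such coefficients a \emph{localized} operator.

\begin{lemma}\label{algebra}
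We have $\|gh\|_\alpha\le C\|g\|_0\|h\|_\alpha$ and $\|gh\|_1\le C\|g\|_{1/2}\|h\|_{1/2}$. If $\Theta$ is smooth and $g$ is real, then $\|\Theta(g)\|_0$ is bounded in terms of $\Theta$ and $\|g\|_0$.
\end{lemma}

\begin{proof}
The product estimates follow from $Z(gh)=(Zg)h^+ +gZh$ and the fact that $P_m(P_{m'}g\,P_{m''}h)=0$ for $|m-m'-m''|>1$.

For the last assertion, let $|g|_*=|g^{[\infty]}|_0+\vartheta^{-1}|(Zg)^{[2]}|_0$ and $[g]=\sum_m|P_mg|_*$. Up to constants, both are algebra norms. Moreover
\[
|g|_*\le[g]\le C(|g|_*+|g_{xx}|_*),
\]
and $\|g\|_0$ is equivalent to $[g]+[g_x]+[g_{xx}]$. The mean value theorem bounds $|\Theta(g)|_*$. The chain rule and the displayed inequality then bound $[\Theta(g)]$ in terms of $\|g\|_0$, for every smooth $\Theta$. Apply this to $\Theta'$ and $\Theta''$ in the formulas $\Theta(g)_x=\Theta'(g)g_x$ and $\Theta(g)_{xx}=\Theta'(g)g_{xx}+\Theta''(g)(g_x,g_x)$.
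\end{proof}

We say that $R$ is a \emph{remainder of size $t$} if
\[
R=R_1+DR_2,\qquad \|R_1^{[2]}\|_{\ell^1}+\|R_2^{[2]}\|_{\ell^2}\lesssim\vartheta t .
\]
A map is \emph{causal} if its value at time $k$ depends only on its argument and on $X$ at times $k'\le k$.

\subsection{The end states}

Let $B_-$ and $B_+$ be the operator $B$ of \eqref{B} with $\Phi$ replaced by $u_l$ and $u_r$. Put $L_\pm=1-B_\pm$.

\begin{lemma}\label{free}
There are causal linear maps $K_\pm$ and $\widetilde K_\pm$, and maps $\overline K_\pm$ acting at each time separately, with the following properties.
\begin{enumerate}
\item[\rm(a)] $\|K_\pm g\|_0+\|\widetilde K_\pm g\|_{1/2}\lesssim\|g\|_1$.
\item[\rm(b)] The functions $\mathsf e=\widetilde K_\pm g-DK_\pm g$ and $\mathsf e'=(\TT-B_\pm)K_\pm g-g$ satisfy
\[
|\mathsf e^{[2]}|_0+|(\mathsf e')^{[2]}|_0\lesssim\vartheta\|g\|_1 .
\]
\item[\rm(c)] $(\TT-B_\pm)\widetilde K_\pm g-Dg$ is a remainder of size $\|g\|_1$.
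\item[\rm(d)] $(K_\pm g-\overline K_\pm g)^{[2]}(y)\lesssim\vartheta\jb y^2\|g\|_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H1) we may treat one field at a time. Then $B_\pm$ is the scalar multiplier $b(\kappa)=e^{\ii\sigma\kappa}A_i(u,\kappa)$, where $u=u_l$ or $u_r$. The relative speed $\lambda=\lambda_i(u)-\sigma$ satisfies $\delta/2\le|\lambda|\le C$.

\emph{Step 1. Nonresonant frequencies.}
Let $\omega_m\in(-\pi,\pi]$ be congruent to $2\pi m\sigma$ modulo $2\pi$. Call $m$ \emph{resonant} if $|\omega_m|\le\delta^4$. For such $m$, let $\Pi_m=\psi((\kappa-2\pi m)/\delta^2)$, and let $\Pi$ be the sum of these multipliers.

Write $\kappa=2\pi m+\eta$ with $|\eta|\le\pi$. If $|\eta|\ge\delta^5$, then $|1-b|\ge c\delta^{10}$ by (H2). If $|\eta|\le\delta^5$ and $m$ is not resonant, then $|1-b|\ge c\delta^4$. Hence $h_0=(1-\Pi)/(1-b)$ is tame. Moreover
\begin{equation}\label{nonres}
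(\TT-b)h_0g=(1-\Pi)g+h_0Zg .
\end{equation}

\emph{Step 2. Resonant frequencies.}
Let $m$ be resonant, and let $\eta$ range over the complex disc $|\eta|<8\delta^2$. By \eqref{nu},
\[
b=e^{\ii(\omega_m-\varphi(\eta))},\qquad \varphi(\eta)=\lambda\eta-\ii\nu_i\eta^2+O(\eta^3),\qquad\varphi'=\lambda(1+O(\delta)).
\]
So $b=1$ at exactly one point $\eta_m$ of the disc, and $\eta_m=(1+O(\delta))\omega_m/\lambda=O(\delta^3)$. Taking imaginary parts in $\varphi(\eta_m)=\omega_m$ gives $\operatorname{Im}(\lambda\eta_m)\ge c|\eta_m|^2$.

We compare $b$ with the damped translation
\[
\tilde b=e^{-\ii\lambda(\eta-\eta_m)}=\zeta_m\tau_{-\lambda},\qquad \zeta_m=e^{\ii\lambda(2\pi m+\eta_m)},\qquad|\zeta_m|\le e^{-c|\eta_m|^2}.
\]
The functions
\[
\gamma=\frac{1-b}{1-\tilde b},\qquad h_1=\frac{d(\eta)-d(\eta_m)}{1-\tilde b},\qquad h_2=\frac{\gamma(0)-\gamma(\eta)}{d(\eta)}
\]
are holomorphic and $\lesssim1$ in the disc, and
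\begin{equation}\label{gamma}
|\gamma(\eta)-1|\le C(|\eta|+|\eta_m|)/\delta\le C\delta .
\end{equation}
By Cauchy's estimates, $\gamma^{\pm1}$, $h_1$ and $h_2$ act as tame multipliers on functions with spectrum in $|\eta|\le4\delta^2$.

Put $g_m=\gamma^{-1}\Pi_mg$ and
\begin{equation}\label{V}
V_m(x,k)=\sum_{s\ge0}\zeta_m^s\,g_m(x-s\lambda,\,k-1-s),\qquad \widetilde V_m=d(\eta_m)V_m+h_1g_m .
\end{equation}
Let $\overline V_m$ be the same series with $k-1-s$ replaced by $k$. The convergence of these series is shown below. Summing over the resonant $m$, define
\[
Kg=h_0g+\sum V_m,\qquad\widetilde Kg=Dh_0g+\sum\widetilde V_m,\qquad\overline Kg=h_0g+\sum\overline V_m .
\]
By \eqref{V}, $(1-\tilde b)V_m=g_m-ZV_m$. Multiplying this identity by $\gamma$ and by $h_1$, we find
\begin{equation}\label{res}
\begin{aligned}
(\TT-b)V_m&=\Pi_mg+(1-\gamma)ZV_m,\\
\widetilde V_m-DV_m&=h_1ZV_m,\\
(\TT-b)\widetilde V_m&=D\Pi_mg+h_1Zg_m+d(\eta_m)(1-\gamma(0))ZV_m+D\big(d(\eta_m)h_2ZV_m\big).
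\end{aligned}
\end{equation}

\emph{Step 3. Envelopes.}
Let $x\in X(k)+y+[0,1]$. The point $x-s\lambda$ can lie in $X(k-1-s)+z+[0,1]$ only if
\begin{equation}\label{cross}
|z-y+s\lambda-X(k)+X(k-1-s)|\le1 .
\end{equation}
This implies $|y-z|\le C(s+1)$. Now fix $y$, $z$, and either $k$ or $k-1-s$. Two solutions $s,s'$ of \eqref{cross} satisfy
\[
|\lambda||s-s'|\le2+\delta^{-1}|s-s'|^{1/2}.
\]
So there are at most $C\delta^{-4}$ solutions. Hence the series for $V_m$ converges absolutely and boundedly, and $V_m$ has spectrum in $|\eta|\le4\delta^2$. The same is clear for $\overline V_m$. Schur's test in the time variable gives
\begin{equation}\label{env}
V_m^{[\infty]}\lesssim\mathsf k_m*g_m^{[\infty]},\qquad (ZV_m)^{[2]}\lesssim\mathsf k_m*(Zg_m)^{[2]},\qquad\mathsf k_m(y)=e^{-c|\eta_m|^2|y|}.
\end{equation}

For every sequence $h\ge0$ we claim that
\begin{equation}\label{kernel}
|\mathsf k_m*h|_0+|\eta_m|\,|\mathsf k_m*h|_{1/2}+|\eta_m|^2\|\mathsf k_m*h\|_{\ell^1}\le C|h|_1 .
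\end{equation}
Only the middle term needs comment. We have $|\eta_m|\mathsf k_m(y)\le C\jb y^{-1/2}$. Splitting the convolution at $|y-z|=|y|/2$ therefore bounds the supremum in $|\cdot|_{1/2}$. The sum in $|\cdot|_{1/2}$ is bounded because
\[
\sup_z\sum_y\jb y^{-1/2}|\eta_m|\mathsf k_m(y-z)\le C,
\]
as one sees by splitting at $|y|=|\eta_m|^{-2}$.

The constant in \eqref{kernel} does not depend on $\eta_m$. This is why no small divisor appears. Since $|d(\eta_m)|+|1-\gamma(0)|\lesssim|\eta_m|$, assertions (a)--(c) follow from \eqref{nonres}, \eqref{res}, \eqref{env} and \eqref{kernel} by summing over $m$.

\emph{Step 4. Proof of {\rm(d)}.}
We have
\[
(\overline V_m-V_m)(x,k)=\sum_{s\ge0}\zeta_m^s\sum_{s'=0}^s(Zg_m)(x-s\lambda,\,k-1-s').
\]
Suppose that $x\in X(k)+y+[0,1]$ and $x-s\lambda\in X(k-1-s')+z+[0,1]$. Then $|z-y+s\lambda|\le1+\delta^{-1}\sqrt{s+1}$, and so $s+1\lesssim\jb y\jb z$. Minkowski's inequality yields
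\[
(\overline V_m-V_m)^{[2]}(y)\lesssim\jb y^2\sum_z\jb z^2(Zg_m)^{[2]}(z).
\]
Summing over $m$ gives (d).
\end{proof}

\subsection{Matching across the shock}

Choose smooth functions $\chi_\pm$ with $\chi_+^2+\chi_-^2=1$, such that $\chi_\pm=1$ for $\pm x\ge1$. The operators
\[
C_\pm=L\chi_\pm-\chi_\pm L_\pm=\chi_\pm B_\pm-B\chi_\pm,\qquad \widetilde C_\pm=\chi_\pm B_\pm-\widetilde B\chi_\pm
\]
are localized. From now on, an operator $Q$ on functions of $x$ acts on functions of $(x,k)$ as $\tau_{-X(k)}Q\tau_{X(k)}$ at time $k$. This convention applies in particular to $B$, $\widetilde B$, $\chi_\pm$, $C_\pm$ and $\widetilde C_\pm$.

\begin{lemma}\label{local}
There are linear operators $S_\pm$, acting at each time separately, such that
\[
\|S_\pm h\|_3\lesssim\|h\|_3,\qquad \sum_\pm\big(\chi_\pm+C_\pm\overline K_\pm\big)S_\pm h=h .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_\epsilon=(\epsilon+L)^{-1}$. By Lemma \ref{goodman}, along some sequence $\epsilon\to0$ these operators converge weakly to an operator $\Gamma:L^2_2\to L^2_{-2}$, and $L\Gamma=1$. Put
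\[
S_\pm^\epsilon=(\epsilon+L_\pm)\chi_\pm\Gamma_\epsilon=\chi_\pm+Q^\epsilon_\pm,\qquad Q_\pm^\epsilon=(L_\pm\chi_\pm-\chi_\pm L)\Gamma_\epsilon .
\]
Let $S_\pm=L_\pm\chi_\pm\Gamma=\chi_\pm+Q_\pm$ be the weak limits.

We estimate $Q=Q_\pm$ by commutators, as in \cite{Be}. A localized operator maps $L^2_{-2}$ to $L^2_4$ with norm $\lesssim1$. Also $[\partial_x,\Gamma_\epsilon]=\Gamma_\epsilon[\partial_x,B]\Gamma_\epsilon$, and $[\partial_x,B]$ is localized. So $Q^\epsilon$ and its first five iterated commutators with $\partial_x$ map $L^2_2$ to $L^2_4$ with norm $\lesssim1$. Consequently
\[
\|(\partial_x-2\pi\ii m')^jQ^\epsilon P_{m'}h\|_{L^2_4}\lesssim\|P_{m'}h\|_{L^2_2},\qquad j\le4,
\]
and the same holds for $[\partial_x,Q^\epsilon]$. Applying $P_m$ and passing to the limit, we obtain
\begin{equation}\label{blocks}
|P_mQP_{m'}h(x)|+|P_m[\partial_x,Q]P_{m'}h(x)|\lesssim\jb x^{-4}\jb{m-m'}^{-4}\|P_{m'}h\|_{L^2_2}.
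\end{equation}

Now let $h$ depend on $k$. The $\ell^q_k$ norm of $\|h(X(k)+\cdot,k)\|_{L^2_2}$ is at most $C|h^{[q]}|_3$. The operators that represent $Q$ at times $k+1$ and $k$ differ by an integral of translates of $[\partial_x,Q]$ over an interval of length $|\dot X(k)|$. Finally, $\sum_m\jb m^2\jb{m-m'}^{-4}\le C\jb{m'}^2$. With these three facts, \eqref{blocks} gives $\|Qh\|_3\lesssim\|h\|_3$.

For the identity, it suffices to prove at a fixed time that
\begin{equation}\label{lap}
\overline K_\pm S_\pm h=\chi_\pm\Gamma h .
\end{equation}
Indeed, the sum in the lemma then equals $\sum_\pm(\chi_\pm L_\pm+C_\pm)\chi_\pm\Gamma h=L\Gamma h=h$.

We use the notation of the previous proof. We have $\chi_\pm\Gamma_\epsilon h=(\epsilon+1-b)^{-1}g^\epsilon$, where $g^\epsilon=S^\epsilon_\pm h$ tends weakly in $L^2_2$ to $g=S_\pm h$. After multiplication by $1-\Pi$, the limit is $h_0g$. For a fixed resonant $m$,
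\[
\frac1{\epsilon+1-b}-\frac1{\gamma(\epsilon+1-\tilde b)}=\frac{\epsilon(\gamma-1)}{\gamma(\epsilon+1-b)(\epsilon+1-\tilde b)} .
\]
For real $\eta$ in the support of $\Pi_m$, the right side is dominated by $C|\gamma-1|/|1-b|$. This function is bounded. Indeed, $1-b$ has a real zero only if $\eta_m=0$. That zero is simple, and then $\gamma(0)=1$ by \eqref{gamma}. The right side also tends to zero for $\eta\ne0$. So its contribution vanishes in the limit. What is left is
\[
(\epsilon+1-\tilde b)^{-1}g^\epsilon_m(x)=\sum_{s\ge0}(1+\epsilon)^{-s-1}\zeta_m^s\,g_m^\epsilon(x-s\lambda),\qquad g^\epsilon_m=\gamma^{-1}\Pi_mg^\epsilon .
\]
Here $g_m^\epsilon\to g_m$ pointwise, and $\jb x^2g_m^\epsilon$ is bounded uniformly in $\epsilon$. So the series tends to $\overline V_m$, which proves \eqref{lap}.
\end{proof}

\begin{lemma}\label{solver}
There is a causal linear map $\mathcal S$ on real functions such that $\|\mathcal Sg\|_{1/2}\lesssim\|g\|_1$ and $(\TT-\widetilde B)\mathcal Sg-Dg$ is a remainder of size $\|g\|_1$.
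\end{lemma}

\begin{proof}
Put
\[
h=-\sum_\pm C_\pm K_\pm(\chi_\pm g),\qquad g_\pm=\chi_\pm g+S_\pm h .
\]
Then $\|h\|_3+\|g_\pm\|_1\lesssim\|g\|_1$. Let $\mathsf e_\pm$ and $\mathsf e'_\pm$ be the functions associated with $g_\pm$ in Lemma \ref{free}(b). Define
\[
w=\sum_\pm\big(D(\chi_\pm K_\pm g_\pm)+\chi_\pm\mathsf e_\pm\big)=\sum_\pm\big(\chi_\pm\widetilde K_\pm g_\pm+[D,\chi_\pm]K_\pm g_\pm\big).
\]
The second expression shows that $\|w\|_{1/2}\lesssim\|g\|_1$.

To compute $(\TT-\widetilde B)w$, use the first expression, the relation $\widetilde BD=DB$, and the formula
\[
(\TT-B)\chi_\pm=\chi_\pm(\TT-B_\pm)+C_\pm+(Z\chi_\pm)\TT ,
\]
together with its analogue for $\widetilde B$ and $\widetilde C_\pm$. The coefficient $Z\chi_\pm$ is $O(|\dot X|)$ and is supported near $X(k)$. So the terms that contain it are remainders of size $\|g\|_1$. The same is true of the image of $\mathsf e_\pm$ or $\mathsf e'_\pm$ under a localized operator, and of $\chi_\pm$ times a remainder. Write $\equiv$ for equality modulo such remainders. By Lemma \ref{free}(c), $(\TT-B_\pm)\mathsf e_\pm\equiv-D\mathsf e'_\pm$. Hence
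\[
(\TT-\widetilde B)w\equiv\sum_\pm\Big(D\big(\chi_\pm g_\pm+\chi_\pm\mathsf e_\pm'+C_\pm K_\pm g_\pm\big)-\chi_\pm D\mathsf e'_\pm\Big)
\equiv D\sum_\pm(\chi_\pm+C_\pm K_\pm)g_\pm .
\]
The last sum equals $g-h+\sum_\pm(\chi_\pm+C_\pm K_\pm)S_\pm h$. By Lemma \ref{free}(d), replacing $K_\pm$ by $\overline K_\pm$ here changes it by a remainder. By Lemma \ref{local} it then equals $g$. We take $\mathcal Sg=\operatorname{Re}w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
Let $\mathcal N(w)=F[\Phi_X+w]-F[\Phi_X]-F'[\Phi_X]w$. By Taylor's formula, \eqref{fixed} and Lemma \ref{algebra},
\[
\|\mathcal N(w)-\mathcal N(\tilde w)\|_1\le C\big(\|w\|_{1/2}+\|\tilde w\|_{1/2}\big)\|w-\tilde w\|_{1/2}
\]
on the unit ball. Let $C\delta^{-n_0}$, with $n_0$ an integer, be the constant in Lemma \ref{solver}. Fix $M=2n_0+12$. For small $\delta$, the map
\[
w\mapsto-\mathcal S\tau_\sigma\big(G_X+\mathcal N(w)\big)
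\]
is a contraction of the ball $\|w\|_{1/2}\le\delta^{n_0+10}$. Its iterates, starting from $0$, are causal and independent of $\vartheta$. Their limit $w$ therefore satisfies (1). It also satisfies \eqref{taileq} with $\vartheta$ in place of $\|\dot X\|_{\ell^2}$. Taking the infimum over $\vartheta$ gives (2).

If $X=0$, the iterates do not depend on $k$, and the right side of \eqref{taileq} vanishes. Together with \eqref{Geq}, this says that $U=\Phi+\bar w$ satisfies $U=\tau_\sigma H[U]$. Since $|\bar w(x)|\le C\jb x^{-1/2}$, $U$ is a discrete shock profile.

For general $X$ we have $\dot X(k)\to0$. Say that $g$ has the limit $\bar g$ if $g(X(k)+x,k)\to\bar g(x)$ for every $x$ as $k\to\infty$. We claim that each operation in the construction carries limits to the limits obtained by performing the same operation with $X=0$. For products and compositions this is clear. For multipliers and sums over $m$ it follows by dominated convergence. For $S_\pm$ it follows from \eqref{blocks}, since the inputs converge in $L^2_2$.

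It remains to consider the series \eqref{V}. Each term converges, by equicontinuity. By \eqref{cross}, for fixed $x$ the sum of the terms with $s\ge s_0$ is $\lesssim\sum_{|z|\ge z_0}g_m^{[\infty]}(z)$, where $z_0\to\infty$ as $s_0\to\infty$, uniformly in $k$. This proves the claim.

Thus every iterate has the corresponding stationary iterate as its limit. The iterates converge uniformly, so $w$ has the limit $\bar w$. Equicontinuity and the bound in (1) make the convergence uniform in $x$.
\end{proof}

\section{Stability analyses}

We return to the original frame, with $x\in\Z$ and $k\ge0$. Assume \eqref{data}, with $\delta_0>0$. Then $\delta_p\le C\delta_0$ for all $p\in I$. Write $\lambda_i^*=\lambda_i(u_*)$, and fix $c_0>0$ with $10c_0\le\lambda^*_{i+1}-\lambda_i^*$ for all $i<n$.

In this section, $O(g_1g_2\cdots)$ denotes a quantity bounded by $C$ times the product of the maxima of the $|g_j(\cdot,k)|$ over the lattice points within a fixed distance of $x$.

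\subsection{The ansatz}

For each $p\in I$ we define a wave $u^p$ and a scalar function $\rho_p$ that increases from $-\delta_p$ to $\delta_p$. We put $\mu_p=D\rho_p$.

\emph{Shock waves.}
Let $Y_p(k)=\sigma_pk+X_p(k)$, with $X_p(k)=0$ for $k\le0$. Let $u^p$, $\rho_p$, $\bar\mu_p$ and $G_p$ be the functions $\Phi$, $\rho$, $\bar\mu$ and $G$ of Section 3, evaluated at $x-Y_p(k)$. Let $w_p$ be the function $w$ of Proposition \ref{tail}, evaluated at $(x-\sigma_pk,k)$. Choose $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and set
\[
k_p=\lceil\delta_p^{-2}\rceil,\qquad\chi_p=\chi\Big(\frac{x-Y_p(k)}{c_0k}\Big)\ \text{ for }k\ge k_p,\qquad\chi_p=0\ \text{ for }k<k_p .
\]

\emph{Rarefaction waves.}
As in \cite{MN}, let $\rho_p$ solve
\[
\rho_t+(\sigma_p+\rho)\rho_x=0,\qquad \rho(x,0)=\delta_p\tanh(\delta_px).
\]
Let $u^p$ be the state on the rarefaction curve with $\lambda_p(u^p)=\sigma_p+\rho_p$. It is an exact smooth solution of \eqref{cl}, which we evaluate at $t=k$. Put $\bar\mu_p=\mu_p$.

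\emph{Contact waves.}
Let $u^p=\frac12(u_p+u_{p+1})+\rho_pr_p(u_p)$. Here $\rho_p(x,0)$ equals $-\delta_p$ for $x<0$ and $\delta_p$ for $x\ge0$, and
\begin{equation}\label{contact}
\rho_p^+=A_p(u_p)\rho_p-b_p\,\tau_{s_p}\mu_p ,
\end{equation}
with a drift $b_p(x,k)$. Again put $\bar\mu_p=\mu_p$.

Now define
\[
\bar u=u_-+\sum_{p\in I}(u^p-u_p),\qquad w=\sum_{p\in I_S}\chi_pw_p,\qquad\phi=u-\bar u-w,\qquad\phi_i=l_i(\bar u)\phi ,
\]
and, in this section, $\bar\mu=\sum_{p\in I}\bar\mu_p$. The shifts and drifts are chosen as
\begin{equation}\label{feedback}
\dot X_p=\frac1{\delta_p}\sum_x\mu_p\phi_p\quad(p\in I_S),\qquad b_p=\nabla\lambda_p(\bar u)\cdot\phi\quad(p\in I_C).
\end{equation}
By linear degeneracy, $b_p$ is a combination of the $\phi_i$ with $i\ne p$. By Proposition \ref{tail}(1), these definitions form an explicit recursion in $k$. It can be continued as long as the shifts, extended by constants, remain admissible.

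Suppose that the recursion has reached time $T$. We write $\Sum$ for the sum over $x\in\Z$ and $0\le k<T$. For $p\in I_S$, let
\[
\Lambda_p=\sup_{y\in\Z}\ \sum_{k_p\le k<T,\ |y|\le3c_0k}\big|\phi(\lceil Y_p(k)\rceil+y,k)\big|^2 .
\]
Define
\begin{align*}
\Lambda&=\Sum\Big(\sum_{i\ne j}\phi_i^2\phi_j^2+\sum_{p\in I}\sum_{i\ne p}\mu_p\phi_i^2+\bar\mu^2|\phi|^2\Big)+\sum_{p\in I_S}\delta_p^4\Lambda_p,\\
N(T)^2&=\delta_0^{1/4}+\max_{k\le T}\|\phi(\cdot,k)\|^2+\Sum\Big(|D\phi|^2+\sum_{p\in I_S\cup I_R}\mu_p\phi_p^2\Big)+\Lambda .
\end{align*}

\begin{proposition}\label{apriori}
There are constants $N_*>0$ and $C_1$ such that $N(T)\le N_*$ implies $N(T)\le C_1\delta_0^{1/8}$.
\end{proposition}

Until this is proved, we assume that $N=N(T)$ is small. Note that $\delta_0\le N^8$. From $\|v\|_\infty^2\le2\|v\|\|Dv\|$ and \eqref{P1},
\begin{equation}\label{basic}
\sum_{k<T}\|\phi\|_\infty^4\le CN^4,\qquad\Sum\bar\mu_p|\phi|^2\le CN^2\quad(p\in I_S\cup I_R).
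\end{equation}
From \eqref{feedback} and the Cauchy--Schwarz inequality,
\begin{equation}\label{shiftest}
|\dot X_p|\le CN,\quad |b_p|\le CN\quad(k\le T),\qquad\delta_p\sum_{k\le T}\dot X_p^2\le CN^2 .
\end{equation}
So the shifts, kept constant after time $T+1$, are admissible, and $|Y_p(k)-\lambda_p^*k|\le c_0k$.

\subsection{Estimates for the error terms}

The next two lemmas hold for $k\le T$. Let
\[
\Omega_p=\{|x-\lambda_p^*k|<5c_0k\},\qquad e_k=\sum_{p\in I}\delta_pe^{-c\delta_pk},\qquad\iota=\sum_{p\in I}\bar\mu_p|\bar u-u^p| .
\]
The sets $\Omega_p$ are disjoint. We have $e_k\le C/k$ and $\|e_k\|_{\ell^{4/3}}\le C\delta_0^{1/4}$. Put $\varsigma_p=-1$ for $p\in I_S$, and $\varsigma_p=1$ otherwise.

\begin{lemma}\label{waves}
For $p\in I$ we have $\mu_p\ge0$, $\sum_x\mu_p=2\delta_p$, and
\begin{equation}\label{rhot}
\rho_p^+-\rho_p=\begin{cases}-\sigma_p\mu_p+O(N\mu_p),&p\in I_S\cup I_R,\\
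-\sigma_p\mu_p+D\,O(\mu_p)-b_p\tau_{s_p}\mu_p,&p\in I_C.\end{cases}
\end{equation}
Moreover,
\begin{equation}\label{inter}
|\bar u-u^p|\le Ce_k\ \text{ in }\Omega_p,\qquad\sum_xO(\iota)\le C\delta_0e_k .
\end{equation}
For every smooth function $\Theta$,
\begin{equation}\label{Theta}
D\Theta(\bar u)=\sum_{p\in I}\varsigma_p\mu_p\,\partial_p\Theta(\bar u)+\cdots,\qquad
\Theta(\bar u^+)-\Theta(\bar u)=\sum_{p\in I}\varsigma_p(\rho_p^+-\rho_p)\partial_p\Theta(\bar u)+\cdots,
\end{equation}
where the omitted terms are $O(\iota+\bar\mu^2+\delta_0\sum_{p\in I_S\cup I_R}\bar\mu_p)$.
\end{lemma}

\begin{proof}
For a shock, \eqref{rhot} follows from \eqref{rho} and \eqref{shiftest}.

For a rarefaction wave, let $h=\delta_p^2-\rho_p^2$. This is the initial slope at the foot of the characteristic through $(x,t)$. We have
\begin{equation}\label{burgers}
\partial_x\rho_p=\frac h{1+th},\qquad|\partial_x^2\rho_p|\le\frac{2\delta_p\,\partial_x\rho_p}{(1+th)^2}.
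\end{equation}
The first derivatives of $\log h$ and $\log(1+th)$ in $(x,t)$ are $O(\delta_p)$. This gives \eqref{rhot}.

For a contact wave, \eqref{rhot} holds because $A_p(u_p)-1+\sigma_pD$ is divisible by $D^2$. Applying $D$ to \eqref{contact} shows that $\mu_p$ evolves like the law of a Markov chain. The mass at $y$ jumps to $y-s$ with probability $A_{ps}(u_p)$, except that the amount $b_p(y-s_p)$ of probability is moved from $s=s_p$ to $s=s_p-1$. By (H3) and \eqref{shiftest}, these probabilities are nonnegative. So $\mu_p\ge0$, and its mass is conserved. The jumps are bounded and have mean $\lambda_p^*+O(N)$. Hence, for small $t>0$,
\[
\sum_xe^{\pm t(x-\lambda_p^*k)}\mu_p\le2\delta_pe^{C(tN+t^2)k}.
\]

In all three cases, the mass of $\bar\mu_p$ in $|x-\lambda_p^*k|\ge4c_0k$ is therefore at most $C\delta_pe^{-c\delta_pk}$. For contact waves this follows from the last inequality, and for the other waves from the explicit formulas. Since $Du^p=O(\bar\mu_p)$ and $|\bar u-u^p|\le C\delta_0$ everywhere, we obtain \eqref{inter}.

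Finally, $Du^p=\varsigma_p\mu_pr_p(u^p)$ and $(u^p)^+-u^p=\varsigma_p(\rho_p^+-\rho_p)r_p(u^p)$. These formulas are exact for contact waves and hold up to $O(\delta_0\bar\mu_p)$ for the other waves. Taylor's formula gives \eqref{Theta}.
\end{proof}

\begin{lemma}\label{residual}
We have $(\bar u+w)^+-H[\bar u+w]=\mathcal R+DE_1$, where
\begin{equation}\label{R}
\mathcal R=\sum_{p\in I_S}\dot X_p\big(\mu_pr_p(u_*)+O(\delta_0\bar\mu_p)\big)-\sum_{p\in I_C}b_p(\tau_{s_p}\mu_p)r_p(u_p)+E_0+\sum_{p\in I_S}E^p .
\end{equation}
The term $E^p$ vanishes unless $k\ge k_p$ and $|x-\lceil Y_p(k)\rceil|\le3c_0k$. Moreover,
\begin{equation}\label{E}
\|E_0\|_{\ell^{4/3}_k\ell^1_x}+\|E_1\|_{\ell^2_k\ell^2_x}\le C\delta_0^{1/4},\qquad
\sum_y\big\|E^p(\lceil Y_p(k)\rceil+y,k)\big\|_{\ell^2_k}\le C\delta_p^9 .
\end{equation}
\end{lemma}

\begin{proof}
We have $DF[\bar u]-\sum_pDF[u^p]=O(\iota)$. By \eqref{inter}, this term goes into $E_0$. The supports of the different $\chi_p$ are far apart. So it remains to consider the residuals $(u^p)^+-H[u^p]$ and the contributions of the tails one at a time.

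For a contact wave, the residual is exactly $-b_p(\tau_{s_p}\mu_p)r_p(u_p)$, by (H3).

For a rarefaction wave, the residual is bounded by $C$ times the supremum of $|\partial_x^2\rho_p|+|\partial_x\rho_p|^2$ over a bounded neighborhood of $(x,k)$. By \eqref{burgers} and the sentence after it, its $\ell^1_x$ norm is at most
\[
C\int_{-\delta_p}^{\delta_p}\Big(\frac{\delta_p}{(1+k\delta_p(\delta_p-|\rho|))^2}+\frac{\delta_p^2}{1+k\delta_p^2}\Big)d\rho\le\frac{C\delta_p^2}{1+k\delta_p^2}.
\]
The $\ell^{4/3}_k$ norm of this is $O(\delta_p^{1/2})$, so the term goes into $E_0$.

For a shock, the residual is
\[
\Phi(x-Y_p-\sigma_p-\dot X_p)-\Phi(x-Y_p-\sigma_p)+DG_p .
\]
By \eqref{Phiest}, the first two terms give the first sum in \eqref{R}. We combine $DG_p$ with the contribution of the tail. Let $J_p=F[u^p+w_p]-F[u^p]$. Writing \eqref{taileq} in the present frame, we get
\begin{align*}
&DG_p+(\chi_pw_p)^+-\chi_pw_p+D\big(F[\bar u+\chi_pw_p]-F[\bar u]\big)\\
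&\quad=(1-\chi_p)DG_p+\chi_p(R_1+DR_2)+(\chi_p^+-\chi_p)w_p^+ +[D,\chi_p]J_p\\
&\qquad+D\big(F[\bar u+\chi_pw_p]-F[\bar u]-\chi_pJ_p\big).
\end{align*}
The first term on the right goes into $E_0$, by \eqref{Phiest}. So does the third at the single time $k=k_p-1$, when its $\ell^1_x$ norm is $O(k_p\delta_p^{10})$.

Let $k\ge k_p$ and $y=x-\lceil Y_p(k)\rceil$. The differences of $\chi_p$ in $x$ and $k$ are $O(1/k)$, and they vanish unless $c_0k/2\le|y|\le3c_0k$. We put $\chi_pR_2$ into $E_1$. We put $\chi_pR_1-[D,\chi_p]R_2$, and the third and fourth terms, into $E^p$. The norm of $E^p$ in \eqref{E} is then at most
\[
C\sum_y\Big(R_1^{[2]}(y)+\jb y^{-1}R_2^{[2]}(y)+\jb y^{-1/2}w_p^{[\infty]}(y)\Big)\le C\delta_p^9 .
\]
By \eqref{inter}, the flux in the last term is $O(|w_p|/k)+O(|w_p|^2)\mathbf 1_{|y|\ge c_0k/2}$. The square of its $\ell^2_k\ell^2_x$ norm is at most
\[
C\delta_p^{20}+C\sum_y\jb y\,w_p^{[\infty]}(y)^4\le C\delta_p^{20}.
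\]
It goes into $E_1$.
\end{proof}

\subsection{Basic energy estimate}

Put $N_1=N^2+\Lambda^{1/2}$, so that $N_1\le2N$. We use three terms for functions $g(x,k)$.
\begin{itemize}
\item The letter $\theta$ stands for any function with $\Sum|\theta|^2\le CN^2$.
\item The function $g$ is \emph{small} if $\Sum|g|^2\le CN_1^2$.
\item The function $g$ is \emph{negligible} if $\Sum|g|\le CNN_1$.
\end{itemize}
Small functions are of type $\theta$. The product of a small function and $\theta$ is negligible.

By the definition of $\Lambda$, \eqref{basic}, \eqref{shiftest} and \eqref{E}, the following functions are small:
\begin{equation}\label{small}
N\theta,\qquad\bar\mu|\phi|,\qquad\phi_i\phi_j\ (i\ne j),\qquad|\phi|^3,\qquad|w||\phi|,\qquad E_1,\qquad\mathcal R .
\end{equation}
For the fifth we used $\Sum|\chi_pw_p|^2|\phi|^2\le C\delta_p^{20}\Lambda_p$. Using also \eqref{inter} and H\"older's inequality, we find that the following functions are negligible:
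\begin{equation}\label{negl}
\begin{gathered}
|E_0||\phi|,\qquad|E^p||\phi|,\qquad\iota|\phi|^2,\qquad N\bar\mu_p|\phi|^2\ \ (p\notin I_C),\qquad\delta_0|\dot X_p|\bar\mu_p|\phi|\ \ (p\in I_S),\\
\mu_p\phi_i\phi_j\quad\text{if $i\ne p$, and either $j\ne p$ or $p\notin I_C$.}
\end{gathered}
\end{equation}
Both $D\phi$ and $D\phi_i=l_i(\bar u)D\phi+O(\bar\mu|\phi|)$ are of type $\theta$. So the two lists remain valid when the factors are evaluated at neighboring points.

From now on, $f'$, $\lambda_i$, $l_i$ and $r_i$ are evaluated at $\bar u$ unless another argument is shown. Let
\[
\mathsf c_j=\tfrac12f''(r_j,r_j),\qquad\mathsf c_{ij}=l_i\mathsf c_j .
\]
Differentiating $f'r_p=\lambda_pr_p$ along $r_p$ and using (H3), we see that
\begin{equation}\label{flat}
\mathsf c_p\equiv0\qquad(p\in I_C).
\end{equation}
Define the constant coefficient difference operator $\beta_i$ by $A_i(u_*)=1-\lambda_i^*D+\beta_iD^2$. Put
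\[
\mathcal Q_i(v)=\lambda_i^*(Dv)^2+2(Dv)\tau_{-1}\beta_iDv-\big((A_i(u_*)-1)v\big)^2 .
\]
Then $\mathcal Q_i(v)=O(|Dv|^2)$, and summation by parts gives $\sum_x\mathcal Q_i(v)=\mathcal D_i(v)$.

\begin{lemma}\label{energy}
For each $i$,
\begin{equation}\label{localenergy}
(\phi_i^+)^2-\phi_i^2+D\mathcal F_i=-\mathcal Q_i(\phi_i)+\mathcal I_i+\text{\rm negligible terms},
\end{equation}
where $\mathcal F_i=\lambda_i\phi_i^2+\frac43\mathsf c_{ii}\phi_i^3+\phi_i\theta$ and
\[
\mathcal I_i=\begin{cases}\mu_i\phi_i^2-2\dot X_i\mu_i\phi_i,&i\in I_S,\\-\mu_i\phi_i^2,&i\in I_R,\\0,&\text{otherwise}.\end{cases}
\]
\end{lemma}

\begin{proof}
By Lemma \ref{residual}, $\phi^+=\phi-DJ-\mathcal R$ with $J=F[\bar u+w+\phi]-F[\bar u+w]+E_1$. Taylor's formula, (H1) and \eqref{small} give
\begin{equation}\label{J}
l_iJ=\lambda_i\phi_i-\beta_iD\phi_i+\sum_j\mathsf c_{ij}\phi_j^2+g_i,\qquad g_i\text{ small}.
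\end{equation}
In particular $\phi^+-\phi$ is of type $\theta$. The $i$-th component satisfies
\begin{equation}\label{comp}
\phi_i^+-\phi_i=-D(l_iJ)+\mathcal Z_i,\qquad\mathcal Z_i=(Dl_i)\tau_{-1}J+(l_i^+-l_i)\phi^+-l_i\mathcal R .
\end{equation}
The right side equals $(A_i(u_*)-1)\phi_i$ plus a small function. So, up to negligible terms,
\[
(\phi_i^+)^2-\phi_i^2=\big((A_i(u_*)-1)\phi_i\big)^2-2\phi_iD(l_iJ)+2\phi_i\mathcal Z_i .
\]
We treat the last two terms in turn, using $g\,Dh=D(gh)-(Dg)\tau_{-1}h$.

\emph{The flux term.}
We have the identities
\begin{align*}
2\phi_iD(\lambda_i\phi_i)&=D(\lambda_i\phi_i^2)+(D\lambda_i)\phi_i^2+(\tau_{-1}\lambda_i)(D\phi_i)^2,\\
2\phi_iD(g_i-\beta_iD\phi_i)&=D(\phi_i\theta)+2(D\phi_i)\tau_{-1}(\beta_iD\phi_i-g_i),\\
2\phi_iD(\mathsf c_{ii}\phi_i^2)&=\tfrac43D(\mathsf c_{ii}\phi_i^3)+\tfrac23(D\mathsf c_{ii})\phi_i^3+O(|\phi||D\phi_i|^2).
\end{align*}
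In the first we may replace $\tau_{-1}\lambda_i$ by $\lambda_i^*$. By \eqref{Theta} and \eqref{negl}, the term $(D\lambda_i)\phi_i^2$ equals $\varsigma_i\mu_i\phi_i^2$ up to negligible terms if $i\in I_S\cup I_R$, and is negligible otherwise.

The function $\bar\mu|\phi_i|^3$ is negligible unless $i\in I_C$, and in that case $\mathsf c_{ii}\equiv0$. So $(D\mathsf c_{ii})\phi_i^3$ is always negligible. For $j\ne i$, the term $\phi_iD(\mathsf c_{ij}\phi_j^2)=O(\phi_i\phi_j\theta)$ is negligible. This accounts for all the terms of \eqref{localenergy} except $-2\dot X_i\mu_i\phi_i$.

\emph{The term $\phi_i\mathcal Z_i$.}
Write $\simeq$ for equality up to negligible terms and terms $D(\phi_i\theta)$. The product rule shows that
\begin{equation}\label{parts}
\phi_i\,(\Theta(\bar u)\cdot\phi)\,D\,O(\bar\mu)\simeq0
\end{equation}
for every smooth $\Theta$.

The factors $Dl_i$ and $l_i^+-l_i$ are $O(\bar\mu)$. So in $\phi_i\mathcal Z_i$ we may replace $\phi^+$ by $\phi$, and $\tau_{-1}J$ by $f'\phi+\sum_j\mathsf c_j\phi_j^2$. The resulting cubic terms are negligible as above, by \eqref{flat}. For the quadratic terms use \eqref{Theta}, \eqref{rhot} and \eqref{parts}. Note that $b_p\,O(\mu_p|\phi|^2)$ is negligible, because $b_p$ does not involve $\phi_p$. Note also that replacing $\sigma_p$ by $\lambda_p$ costs $O(N\mu_p|\phi|^2)$ for $p\notin I_C$, and $O(\iota|\phi|^2)$ for $p\in I_C$. We obtain
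\[
\phi_i\big((Dl_i)\tau_{-1}J+(l_i^+-l_i)\phi^+\big)\simeq\sum_{p\in I}\varsigma_p\mu_p\phi_i\,(\partial_pl_i)(f'-\lambda_p)\phi .
\]
The vector $(f'-\lambda_p)\phi$ does not involve $\phi_p$. So, by \eqref{negl}, only a term with $p=i\in I_C$ survives. For such $i$, differentiating $l_if'=\lambda_il_i$ along $r_i$ gives
\[
(\partial_il_i)(f'-\lambda_i)\phi=-l_if''(r_i,\phi)=-\nabla\lambda_i\cdot\phi=-b_i .
\]
The surviving term is thus $-\mu_i\phi_ib_i$.

On the other hand, \eqref{R}, \eqref{negl} and \eqref{parts} give
\[
-\phi_il_i\mathcal R\simeq\begin{cases}-\dot X_i\mu_i\phi_i,&i\in I_S,\\ \mu_i\phi_ib_i,&i\in I_C,\\0,&\text{otherwise}.\end{cases}
\]
The two contact terms cancel, and \eqref{localenergy} follows.
\end{proof}

\subsection{Estimates for the wave interactions}

\begin{lemma}\label{Lambda}
We have $\Lambda\le CN^4$.
\end{lemma}

\begin{proof}
By \eqref{basic} and \eqref{shiftest}, the right side of \eqref{localenergy} has $\ell^1_k\ell^1_x$ norm at most $CN^2$. Let $\alpha(x,k)$ be a bounded weight. Multiplying \eqref{localenergy} by $\alpha^+$ and summing by parts, we get
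\begin{equation}\label{weighted}
\Big|\Sum\big(\mathcal F_i\,\tau_1D\alpha^+ +\phi_i^2(\alpha^+-\alpha)\big)\Big|\le CN^2\sup|\alpha| .
\end{equation}
The same holds on any subinterval of $0\le k<T$. We make four choices of $\alpha$.

\emph{Step 1. A wave and a transversal component.}
Let $p\in I$, $i\ne p$ and $\alpha=\rho_p$. By \eqref{rhot}, $\tau_1D\alpha^+=\mu_p+D\,O(\mu_p)$. The summand in \eqref{weighted} is therefore
\[
(\lambda_i^*-\lambda_p^*)\mu_p\phi_i^2+\phi_i^2\,D\,O(\mu_p)+O(N\mu_p\phi_i^2)+O(\mu_p\phi_i\theta).
\]
After a summation by parts, the second term has the form of the last. Let $S=\Sum\mu_p\phi_i^2$. Since $\mu_p\le C\delta_0$, we have $\Sum O(\mu_p\phi_i^2)\le C(S+\delta_0N^2)$. Hence
\[
S\le C\delta_0N^2+CNS+C(S+\delta_0N^2)^{1/2}\delta_0^{1/2}N,
\]
and so $S\le C\delta_0N^2$.

\emph{Step 2. A contact wave and its own component.}
This step plays the role of the heat kernel estimate of Huang, Li and Matsumura \cite{HLM}. Let $i=p\in I_C$, $\alpha=\rho_p^2$ and $A=A_p(u_p)$. By (H3),
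\[
\mathsf v:=A(\rho_p^2)-(A\rho_p)^2=\frac12\sum_{s,s'}A_{ps}A_{ps'}(\tau_s\rho_p-\tau_{s'}\rho_p)^2\ge c(\tau_{s_p}\mu_p)^2 .
\]
From \eqref{contact} and $D\alpha=O(\delta_0\mu_p)$,
\begin{align*}
\alpha^+-\alpha&=-\sigma_pD\alpha-\mathsf v+D\,O(\delta_0\mu_p)+O(\delta_0b_p\mu_p),\\
\tau_1D\alpha^+&=D\alpha+D\,O(\delta_0\mu_p).
\end{align*}
By \eqref{flat}, $\mathcal F_p=\sigma_p\phi_p^2+O(|\bar u-u^p|)\phi_p^2+\phi_p\theta$. The terms $\sigma_p\phi_p^2D\alpha$ cancel in \eqref{weighted}. After a summation by parts, the summand becomes
\[
-\mathsf v\phi_p^2+\delta_0\,O\big(\mu_p|\phi|\theta+\iota|\phi|^2\big),
\]
where we used that $b_p\phi_p$ is small. Therefore $\Sum\mathsf v\phi_p^2\le C\delta_0N^2$. It follows that $\Sum\mu_p^2\phi_p^2\le C\delta_0N^2$. Together with Step 1 and \eqref{basic}, this gives $\Sum\bar\mu^2|\phi|^2\le C\delta_0N^2$.

\emph{Step 3. Two different components.}
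Let $j\ne i$ and $\alpha(x,k)=\sum_{x'\le x}\phi_j(x',k)^2$. Then $\alpha\le CN^2$ and $\tau_1D\alpha^+=(\phi_j+\theta)^2$. By \eqref{localenergy}, $\alpha^+-\alpha+\mathcal F_j$ has $\ell^1_k\ell^\infty_x$ norm at most $CN^2$. So \eqref{weighted} yields
\[
\Big|\Sum\big(\mathcal F_i(\phi_j+\theta)^2-\phi_i^2\mathcal F_j\big)\Big|\le CN^4 .
\]
The summand equals
\[
\big(\lambda_i^*-\lambda_j^*+O(N)\big)\phi_i^2\phi_j^2+N\phi_i\phi_j\theta+O(N^2\theta^2).
\]
Young's inequality gives $\Sum\phi_i^2\phi_j^2\le CN^4$.

\emph{Step 4. Curves parallel to a shock.}
Let $p\in I_S$ and $y\in\Z$. Put $v_k=\phi_i(\lceil Y_p(k)\rceil+y,k)$, where $k$ ranges over the interval in the definition of $\Lambda_p$. If $|y|\le\delta_p^{-1}$, then $\bar\mu_p\ge c\delta_p^2$ on this curve, and \eqref{basic} gives $\sum v_k^2\le C\delta_p^{-2}N^2$.

Let $|y|>\delta_p^{-1}$. By \eqref{Phiest}, $\lambda_p(\Phi(y))-\sigma_p=-\rho(y)+O(\delta_p^2)$. So the constant $\lambda=\lambda_i(\Phi(y))-\sigma_p$ satisfies $|\lambda|\ge c\delta_p$ for every $i$. Take
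\[
\alpha(x,k)=\min\big\{1,\max\{0,\,x-Y_p(k)-y\}\big\}.
\]
Then $\sum_xD\alpha^+=1$ and $\sum_x(\alpha^+-\alpha)=-\sigma_p-\dot X_p$. Both summands vanish outside a bounded distance from the curve. Near the curve, \eqref{inter} and $k\ge k_p$ give $\bar u=\Phi(y)+O(\delta_p^2)$. So the sum over $x$ in \eqref{weighted} equals
\[
\big(\lambda+O(\delta_p^2)\big)v_k^2+O\big(|v_k|t_k+t_k^2\big),\qquad t_k=\|\theta(\cdot,k)\|+\|\phi(\cdot,k)\|_\infty^2+|\dot X_p(k)| .
\]
By \eqref{basic} and \eqref{shiftest}, $\sum t_k^2\le C\delta_p^{-1}N^2$. Young's inequality gives $\sum v_k^2\le C\delta_p^{-3}N^2$. Hence $\delta_p^4\Lambda_p\le C\delta_0N^2$.

The four steps give $\Lambda\le C(\delta_0N^2+N^4)\le CN^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By Lemma \ref{Lambda}, $N_1\le CN^2$. Sum \eqref{localenergy} over $x$, and over $k<T'$ for any $T'\le T$. For $i\in I_S$, \eqref{feedback} shows that $\sum_x(\mathcal Q_i(\phi_i)-\mathcal I_i)$ is the left side of \eqref{P2}. For the other families it is $\mathcal D_i(\phi_i)$, plus $\sum_x\mu_i\phi_i^2$ if $i\in I_R$. Adding over $i$, we obtain
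\[
N^2\le C\big(\delta_0^{1/4}+\|\phi(\cdot,0)\|^2+N^3\big).
\]
At $k=0$ we have $w=0$, and each $u^p$ differs from a step function by $O(\delta_p^{1/2})$ in $\ell^2$. So $\|\phi(\cdot,0)\|^2\le C\delta_0$. Taking $N_*$ small completes the proof.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We have $N(0)\le C\delta_0^{1/8}$. Suppose that $N(T)\le N_*$, so that $N(T)\le C_1\delta_0^{1/8}$. By \eqref{shiftest} the recursion can be continued to time $T+1$. Lemma \ref{residual} at $k=T$ gives $\|\phi(\cdot,T+1)\|\le CN(T)$. The other new terms in $N(T+1)^2$ are at most $C\|\phi(\cdot,T)\|^2$. Hence $N(T+1)\le CC_1\delta_0^{1/8}\le N_*$ if $\delta_*$ is small.

By induction, $N(T)\le C_1\delta_0^{1/8}$ for all $T$. This proves the bound on $u$, and \eqref{shiftest} gives the bound on the shifts. By \eqref{basic}, $\|\phi(\cdot,k)\|_\infty\to0$. It remains to compare each wave with $\hat u^p$.

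For $p\in I_S$, Proposition \ref{tail}(3) and the decay of $\bar w$ show that $u^p+\chi_pw_p-\hat u^p\to0$ uniformly.

For $p\in I_R$, the $L^1$ contraction for Burgers' equation gives $\|u^p-\hat u^p\|_{L^1(\R)}\le C$ at all times. Both functions have Lipschitz constant $O(1/k)$. So their difference tends to zero uniformly.

For $p\in I_C$, let $\mathring\rho_p(\cdot,k)=A_p(u_p)^k\rho_p(\cdot,0)$. Then $(\mathring\rho_p+\delta_p)/2\delta_p$ is the distribution function of a sum of $k$ independent, identically distributed bounded random variables. By \eqref{nu}, each has mean $\sigma_p$ and variance $2\nu_p(u_p)$. The central limit theorem gives
\begin{equation}\label{clt}
\sup_x\Big|\mathring\rho_p(x,k)-\delta_p\operatorname{erf}\Big(\frac{x-\sigma_pk}{\sqrt{4\nu_p(u_p)k}}\Big)\Big|\to0 .
\end{equation}
The operator $A_p(u_p)$ is a contraction in $\ell^1$. Also, by the bound on $N$,
\[
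\sum_k\|b_p\tau_{s_p}\mu_p\|_{\ell^1}^2\le2\delta_p\sum_{x,k}b_p^2\,\tau_{s_p}\mu_p\le C .
\]
So \eqref{contact} implies that
\begin{equation}\label{l1}
\|(\rho_p-\mathring\rho_p)(\cdot,k)\|_{\ell^1}\le C\sqrt k,\qquad\|(\rho_p-\mathring\rho_p)(\cdot,k)\|_{\ell^1}=o(\sqrt k).
\end{equation}
In the variable $(x-\sigma_pk)/\sqrt k$, the monotone functions $\rho_p$ therefore converge in $L^1_{\rm loc}$ to the continuous profile in \eqref{clt}. They have the same limits at $\pm\infty$ as this profile. Hence they converge uniformly, and \eqref{limit} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
For Riemann data and $k\ge1$, we have $u(x,k)=u^R(x/k)$ outside an interval $|x|\le Ck$. On that interval,
\[
\sum_{|x|\le Ck}(|\phi|+|w|)\le C\sqrt k\,(\|\phi\|+\|w\|)\le C\sqrt k .
\]
Next, consider the $\ell^1$ distance from $u^p$ to the $p$-th wave of $u^R$. For a shock it is at most $C(1+\delta_p|X_p(k)|)\le C\sqrt k$. For a rarefaction wave it is at most $C$. For a contact wave it is at most $C\sqrt k$, by \eqref{l1} and the formula for the variance. Hence
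\[
\sum_x|u(x,k)-u^R(x/k)|\le C\sqrt k .
\]
Since $u^R$ has bounded variation, rescaling gives \eqref{rate}.

The uniform convergence away from the discontinuities follows from \eqref{limit} and $X_p(k)/k\to0$. Finally, let $p\in I_C$. By \eqref{limit}, $|u(x,k)-u^R(x/k)|\ge c\delta_p$ on $|x-\sigma_pk|\le\sqrt k$ for all large $k$. This gives the lower bound.
\end{proof}

\end{document}
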